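\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QM}{\mathcal{Q}}
\newcommand{\T}{^{\intercal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Optimality of the Moment-SOS Hierarchy and Exponential Lower Bounds
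for Robust Polynomial Matrix Inequality Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A robust polynomial matrix inequality (PMI) constraint is usually replaced by a
semidefinite inner approximation, whose quality is measured by its level of
conservatism. We study all such approximations when the $n$ uncertain parameters
range over a sphere or a hypercube. First, we prove that the matrix moment-SOS
hierarchy is optimal up to a quasi-polynomial change of size. If any semidefinite
formulation of size $r$ has conservatism $\vartheta$ for matrices of order $m+1$,
then the hierarchy at order $O(\log^{5/2}(2rm))$ has conservatism
$(1+\varepsilon)\vartheta$ for matrices of order $m$, for fixed degree and
$\varepsilon>0$. Second, we prove unconditional lower bounds. For linear matrix
inequalities with ellipsoidal or interval uncertainty, every formulation of size $r$
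satisfies $\vartheta\ge c\min\{n,m\}^{1/4}/\log^{3/4}(2r)$. Hence a polynomial loss,
as in the approximations of Ben-Tal, El Ghaoui and Nemirovski, is unavoidable at
polynomial size, and bounded conservatism requires size
$\exp(\Omega(\min\{n,m\}^{1/3}))$. Both results come from an elementary identity
that turns a slightly smoothed positive semidefinite matrix function into a sum of
squares with exponentially small error. The method also gives the lower bound
$\exp(\Omega(n^{2/5}))$ for semidefinite relaxations that beat the ratio $7/8$ for
Max-3SAT.
\end{abstract}

\section{Introduction}
Matrix inequalities with uncertain data are a basic modelling tool in robust control
and robust optimization \cite{BEN09,SH06}. Since they must hold for every value of
the uncertain parameters, they are intractable in general. In practice one replaces
them by a stronger constraint that a semidefinite program (SDP) can express. Such a
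replacement is safe, but it discards some feasible decisions.

We consider the robust polynomial matrix inequality (PMI) optimization problem
\begin{equation}\label{eq:RPMIO}
f^\star\coloneqq\inf_{y\in\Y}\ f(y)\quad\text{s.t.}\quad
P(y,x)\succeq0,\ \ \forall x\in\X, \tag{RPMIO}
\end{equation}
where $P$ is a symmetric $m\times m$ polynomial matrix of degree at most $d\ge1$ in
$x$. Scherer and Hol \cite{SH06} replace the constraint by the requirement that
$P(y,\cdot)$ have a matrix sum-of-squares (SOS) certificate of order $k$. Guo and
Wang \cite{GW23} extend this from affine to SOS-convex dependence on $y$ and develop
the dual theory of matrix-valued moments. Their moment-SOS hierarchy converges as
$k\to\infty$. The SOS-convexity removes all error in the variables $y$, so the error
at order $k$ comes entirely from the treatment of $x$.

Two questions are left open by convergence. Could a different SDP of comparable size
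be much less conservative? And how conservative must the best SDP of a given size be?
We address both for the two standard models of uncertainty.

\begin{assumption}\label{assump}
We have $n\ge2$, and $\X$ is either the unit sphere of $\RR^n$ or the hypercube
$\{-1,1\}^n$.
\end{assumption}

For $d=1$ one may replace $\X$ by its convex hull. Assumption \ref{assump}, which is
in force throughout, therefore covers linear matrix inequalities (LMIs) with
ellipsoidal uncertainty and with interval uncertainty.

Let $\bS[x]^m_d$ be the space of symmetric $m\times m$ polynomial matrices of degree
at most $d$, viewed as functions on $\X$. Write $\bar F$ for the mean of $F$ over
$\X$. For $\vartheta\ge1$, put
\begin{align*}
\PP^m_d&\coloneqq\{F\in\bS[x]^m_d\mid F(x)\succeq0,\ \forall x\in\X\},\\
\PP^m_d(\vartheta)&\coloneqq\{F\in\bS[x]^m_d\mid
-\bar F\preceq\vartheta\,(F(x)-\bar F)\preceq\bar F,\ \forall x\in\X\}.
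\end{align*}
The second cone consists of the constraints that stay valid when the deviation from
the nominal value $\bar F$ is multiplied by $\pm\vartheta$. For $d=1$ it consists of
the pencils that are positive semidefinite (PSD) on $\vartheta\X$.

\begin{definition}
A convex set has \emph{size at most $r$} if it is an affine image of the intersection
of the cone $\bS^r_+$ of PSD matrices with an affine subspace. A convex set $\C$ is a
\emph{$\vartheta$-approximation} of $\PP^m_d$ if
$\PP^m_d(\vartheta)\subseteq\C\subseteq\PP^m_d$.
\end{definition}

For $d=1$, the number $\vartheta$ is the usual level of conservatism \cite{BEN09}.
The definition allows arbitrary auxiliary variables and real coefficients, and
imposes no symmetry. Note that $\PP^m_d$ is itself the feasible set of an instance of
\eqref{eq:RPMIO}, in which $y$ is the vector of coefficients of $F$.

For $d=1$, approximations of polynomial size are known with
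$\vartheta\le\sqrt{\min\{n,m\}}$ for ellipsoidal uncertainty \cite{BEN00}, and with
$\vartheta\le\pi\sqrt m/2$ for interval uncertainty by the matrix cube theorem
\cite{BN02}. Much is also known about convergence rates and finite convergence of
moment-SOS hierarchies; see, e.g., \cite{Blo26,FF21,HN24}. These results concern
particular formulations. Scheiderer \cite{Sch18} and Fawzi \cite{Faw21} showed that
cones of nonnegative polynomials and of positive maps in general have no exact
semidefinite formulation, but this does not limit approximations.

For approximations, the closest earlier work is that of Lee, Raghavendra and Steurer
\cite{LRS15}. They proved that polynomial-size SDPs for Boolean constraint
satisfaction are no stronger than SOS relaxations of constant degree. Their
comparison passes to instances with far fewer variables, and for constant-factor
approximation it gives the size bound $n^{\Omega(\log n/\log\log n)}$. Harrow,
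Natarajan and Wu \cite{HNW19} derived quasi-polynomial bounds for optimization over
product vectors at inverse polynomial accuracy. Bounds of the form $\exp(n^c)$ for
constant-factor approximation are known for linear programs \cite{KMR17}, and
symmetric SDPs are treated in \cite{FSP15,LRST14}. We know of no earlier result that
excludes a polynomial-size SDP with $\vartheta=O(1)$ for robust LMIs.

\medskip
\noindent{\bf Contributions.}
\begin{enumerate}
\item We prove that the matrix moment-SOS hierarchy is optimal
(Theorem \ref{th:opt}). If $\PP^{m+1}_d$ has a $\vartheta$-approximation of size $r$,
then the hierarchy gives a $(1+\varepsilon)\vartheta$-approximation of $\PP^m_d$ at
order
\[
k=O\bigl(d^3\varepsilon^{-3/2}\log^{5/2}(2rm/\varepsilon)\bigr).
\]
The number $n$ of uncertain parameters is the same on both sides and does not enter
the bound.
\item We prove lower bounds for all semidefinite formulations
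(Theorem \ref{th:lower}). Every $\vartheta$-approximation of $\PP^m_d$ of size $r$
satisfies
\[
\vartheta\ge c_d\,\frac{\min\{n,m\}^{d/4}}{\log^{(d+2)/4}(2r)},
\qquad\text{and for } d\ge3,\qquad
\vartheta\ge c_d\,\frac{n^{(d-2)/4}}{\log^{d/4}(2r)}.
\]
The bounds are witnessed by random instances of the problem of minimizing the
smallest eigenvalue of a polynomial matrix.
\item The common tool is a decomposition of a smoothed PSD matrix function into
squares (Lemma \ref{lem:squares}). It yields SOS approximations whose degree is
polylogarithmic in the inverse error. In \cite{LRS15} the corresponding dependence is
polynomial, and this difference is what produces exponential bounds.
\item Outside robust optimization, we raise the bound of \cite{LRS15} for
approximating Max-3SAT from quasi-polynomial to $\exp(\Omega(n^{2/5}))$
(Corollary \ref{cor:sat}).
\end{enumerate}

Section \ref{sec:pre} contains the background, and Section \ref{sec:squares} the
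decomposition into squares. We prove optimality of the hierarchy in
Section \ref{sec:opt} and the lower bounds in Section \ref{sec:lower}.
Section \ref{sec:ext} treats constraint satisfaction, and Section \ref{sec:concl}
lists what remains open.

\section{Preliminaries}\label{sec:pre}
We write $\bS^r$ for the symmetric $r\times r$ matrices, $\|\cdot\|$ for the
Euclidean or operator norm, and $\|\cdot\|_F$ for the Frobenius norm. The norms
$\|\cdot\|_p$ and the pairing of functions on $\X$ refer to the uniform probability
measure. Let $\G$ be the orthogonal group if $\X$ is the sphere, and the group of
sign changes if $\X$ is the hypercube. In both cases $\G$ acts transitively. Hence,
for $O$ distributed by Haar measure on $\G$ and every polynomial $e$,
\begin{equation}\label{eq:haar}
\E_O\,e(O^{-1}x)^2=\|e\|_2^2,\qquad\forall x\in\X.
\end{equation}

\subsection{SOS polynomial matrices}
Let $\QM^m_k$ be the cone of matrix functions on $\X$ of the form $W\T W$, where $W$
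is a polynomial matrix of degree at most $k$ with $m$ columns. This cone is convex,
and it is invariant under $\G$ and under congruence by constant matrices. It is also
closed, because a Gram matrix of $F$ in an orthonormal basis has trace $\tr\bar F$.

Describe $\X$ by the PMI $G\succeq0$, where $G=\diag(1-\|x\|^2,\|x\|^2-1)$ for the
sphere and $G=\diag(\pm(1-x_i^2))_i$ for the hypercube. A polynomial of degree at
most $2k$ that vanishes on $\X$ is a combination of these quadrics with multipliers
of degree at most $2k-2$. Every symmetric multiplier of that degree is a difference
of SOS matrices. So $\QM^m_k$ is exactly the truncated matrix quadratic module
$\QM^m_k(G)$ of \cite{GW23}, restricted to $\X$. The hierarchy of order $k$ replaces
$\PP^m_d$ by $\QM^m_k\cap\bS[x]^m_d$, a set of size at most $m\binom{n+k}{k}$.

\subsection{Semidefinite factorizations}
The next two lemmas are standard; see \cite{GPT13} and \cite{BDP15}, respectively.

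\begin{lemma}\label{lem:factor}
Let $\C\ne\emptyset$ have size at most $r$, and let $(\ell_z)_{z\in Z}$ be a
semialgebraic family of affine functions that are nonnegative on $\C$. Then there are
semialgebraic maps $A\colon Z\to\bS^{r+1}_+$ and $B\colon\C\to\bS^{r+1}_+$ with
$\ell_z(F)=\tr(A(z)B(F))$.
\end{lemma}
\begin{proof}
Write $\C=\pi(\bS^r_+\cap\mathcal L)$. After passing to a face of $\bS^r_+$, we may
assume that $\mathcal L$ contains a positive definite matrix. By SDP duality,
$\ell_z(\pi(Y))=\tr(A_zY)+\alpha_z$ on $\mathcal L$, for some $A_z\succeq0$ and
$\alpha_z\ge0$. Take $A(z)=\diag(A_z,\alpha_z)$ and $B(F)=\diag(Y_F,1)$, where
$Y_F\in\bS^r_+\cap\mathcal L$ is a preimage of $F$. Both choices are made from
semialgebraic families of nonempty sets, so they can be made semialgebraically.
\end{proof}

\begin{lemma}\label{lem:rescale}
Let $\mathcal A,\mathcal B\subseteq\bS^R_+$ satisfy $\tr(AB)\le M$ for all
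$A\in\mathcal A$ and $B\in\mathcal B$, where $M>0$. Suppose that neither family has a
common nonzero kernel vector. Then there is $Q\succ0$ with $\tr(QAQ)\le1$ on
$\mathcal A$ and $\tr(Q^{-1}BQ^{-1})\le RM$ on $\mathcal B$.
\end{lemma}
\begin{proof}
A finite sum of members of $\mathcal A$ is positive definite, so the closed convex
hull of $\mathcal B$ is compact. It contains a positive definite matrix. Let $B_0$
maximize the determinant on it. First-order optimality gives $\tr(B_0^{-1}B)\le R$ on
$\mathcal B$, while $\tr(AB_0)\le M$ on $\mathcal A$. Take $Q=(B_0/M)^{1/2}$.
\end{proof}

If one family does have a common kernel vector, compressing both families to its
orthogonal complement lowers $R$ and preserves all the numbers $\tr(AB)$.

\subsection{The noise semigroup}
Let $\Pi_j$ be the orthogonal projection of $L^2(\X)$ onto the spherical harmonics of
degree $j$, or onto the homogeneous multilinear polynomials of degree $j$,
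respectively. Then $\Pi_{\le k}=\Pi_0+\dots+\Pi_k$ projects onto the polynomials of
degree at most $k$. Put
\[
N\coloneqq\sum_jj\,\Pi_j,\qquad T_\tau\coloneqq e^{-\tau N}.
\]
These operators commute with $\G$, and they act entrywise on matrices. For $\tau>0$
there is a random element $O$ of $\G$ with
\begin{equation}\label{eq:average}
T_\tau u(x)=\E\,u(Ox).
\end{equation}
On the hypercube, $O$ changes each sign independently with probability
$(1-e^{-\tau})/2$. On the sphere, $N=\sqrt{\alpha^2-\Delta}-\alpha$ with
$\alpha=(n-2)/2$. The function $s\mapsto\exp(-\tau(\sqrt{\alpha^2+s}-\alpha))$ is
completely monotone and equals $1$ at $0$, so $T_\tau$ is an average of the heat
operators $e^{s\Delta}$. These are induced by Brownian motion on $SO(n)$, which gives
\eqref{eq:average}.

It follows that $T_\tau$ is a symmetric Markov operator, that it preserves pointwise
matrix inequalities, and that it maps $\QM^m_k$ into itself.

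We need to approximate $T_\eta u$ by polynomials in $L^4$. The following lemma is a
form of the heat smoothing estimates for tail spaces \cite{EI20,MN14}, and the sector
in its proof is that of \cite{LP95}. We include the proof to cover both choices of
$\X$.

\begin{lemma}\label{lem:L4}
For $0<\eta\le1$, an integer $h\ge0$ and $u\in L^4(\X)$, there is a polynomial $p$ of
degree at most $h$ with
$\|T_\eta u-p\|_4\le\exp(-h(\eta/6)^{3/2})\,\|u\|_4$.
\end{lemma}
\begin{proof}
We first show that $\|T_zu\|_4\le\|u\|_4$ for complex polynomials $u$ and
$|\arg z|\le\pi/3$. For complex numbers $a,b$, put $\delta=a-b$ and $c=b+s\delta$.
Then
\[
(a-b)\,\overline{(|a|^2a-|b|^2b)}
=\int_0^1\bigl(2|c|^2|\delta|^2+\bar c^{\,2}\delta^2\bigr)\,ds,
\]
and this number lies in the sector $|\arg|\le\pi/6$. Since $T_\tau$ is symmetric and
Markov, $\langle u-T_\tau u,|u|^2u\rangle$ is half of an average of such numbers.
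Dividing by $\tau$ and letting $\tau\to0$ shows that $\langle Nu,|u|^2u\rangle$ lies
in the same sector. So with $u_s=T_{sz}u$ we have
\[
\tfrac{d}{ds}\|u_s\|_4^4
=-4\operatorname{Re}\bigl(z\langle Nu_s,|u_s|^2u_s\rangle\bigr)\le0 .
\]

By the Hahn--Banach theorem, it suffices to bound $|\langle T_\eta u,v\rangle|$ when
$\|u\|_4\le1$, $\|v\|_{4/3}\le1$, and $v$ annihilates all polynomials of degree at
most $h$. By density we may take $u$ to be a polynomial. Then
$\psi(\zeta)=\sum_j\zeta^j\langle\Pi_ju,v\rangle$ is a polynomial divisible by
$\zeta^h$, and $|\psi(e^{-z})|\le1$ for $|\arg z|\le\pi/3$. This sector contains the
segment $2+i[-\pi,\pi]$. Hence $|\psi|\le1$ on the circle $|\zeta|=e^{-2}$, and
$|\psi(\zeta)|\le(e^2|\zeta|)^h$ inside it by the Schwarz lemma. On the arc $|z|=6$
of the sector we have $\operatorname{Re}z\ge3$, so $|\psi(e^{-z})|\le e^{-h}$ there.
Thus the subharmonic function
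\[
\log|\psi(e^{-z})|+h\operatorname{Re}\bigl((z/6)^{3/2}\bigr)
\]
is nonpositive on the boundary of $\{|\arg z|<\pi/3,\ |z|<6\}$. It is therefore
nonpositive at $z=\eta$.
\end{proof}

\section{Smoothing a PSD matrix function into squares}\label{sec:squares}
A PSD matrix function $J$ is the square of $J^{1/2}$. Even after $J$ has been
smoothed, this square root is hard to approximate accurately, because $J$ may have
eigenvalues on many scales. We avoid square roots altogether. If $0\preceq K\preceq I$,
then $0\preceq K-K^2\preceq I/4$. So we smooth, subtract a square, and repeat.

\begin{lemma}\label{lem:squares}
Let $T$ be a Markov operator on a measurable space, and let $J$ be a measurable
function with values in $\bS^R$ and $0\preceq J\preceq I$. Define
\[
J_0\coloneqq J,\qquad K_j\coloneqq TJ_j,\qquad J_{j+1}\coloneqq K_j-4^jK_j^2 ,
\]
where squares are taken pointwise. Then $0\preceq J_j\preceq4^{-j}I$ for all $j$, and
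for every $t\ge1$,
\begin{equation}\label{eq:squares}
T^tJ=\sum_{j=0}^{t-1}4^j\,T^{t-1-j}\bigl(K_j^2\bigr)+J_t .
\end{equation}
\end{lemma}
\begin{proof}
If $0\preceq J_j\preceq4^{-j}I$, then the same holds for $K_j$. The function
$s\mapsto s-4^js^2$ maps $[0,4^{-j}]$ onto $[0,4^{-j-1}]$, which gives the bound for
$J_{j+1}$. Identity \eqref{eq:squares} follows by induction from
$TJ_t=4^tK_t^2+J_{t+1}$.
\end{proof}

Every function squared in \eqref{eq:squares} has just been smoothed, and the
remainder decays geometrically. On $\X$ this gives the following approximation.

\begin{proposition}\label{prop:approx}
Let $J\colon\X\to\bS^R$ be measurable with $0\preceq J\preceq I$, and let
$\tau,\beta\in(0,1/2]$. There are $h=O(\tau^{-3/2}\log^{5/2}(R/\beta))$ and
$S\in\QM^R_h$ such that every entry of $T_\tau J-S$ has $L^2$ norm at most $\beta$.
The implied constant is absolute.
\end{proposition}
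\begin{proof}
Put
\[
t=\lceil\log_4(2/\beta)\rceil,\qquad\eta=\tau/t,\qquad\sigma=\beta/(8R),\qquad
h=\lceil(6/\eta)^{3/2}\log(1/\sigma)\rceil,
\]
and apply Lemma \ref{lem:squares} with $T=T_\eta$. The entries of $J_j$ and $K_j$ are
bounded by $4^{-j}$. By Lemma \ref{lem:L4}, there is a symmetric polynomial matrix
$P_j$ of degree at most $h$ whose entries are within $4^{-j}\sigma$ of those of $K_j$
in $L^4$. By H\"older's inequality, each entry of $K_j^2-P_j^2$ has $L^2$ norm at
most $3R\sigma16^{-j}$. Let
\[
S\coloneqq\sum_{j=0}^{t-1}4^j\,T_\eta^{\,t-1-j}\bigl(P_j^2\bigr).
\]
By \eqref{eq:average}, $S\in\QM^R_h$. By \eqref{eq:squares}, each entry of
$T_\tau J-S$ has $L^2$ norm at most $4R\sigma+4^{-t}\le\beta$.
\end{proof}

\section{Optimality of the matrix moment-SOS hierarchy}\label{sec:opt}
We proceed in two steps. An arbitrary semidefinite approximation first yields matrix
SOS certificates in a small space of functions, which need not be polynomials. We
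then replace that space by the polynomials of low degree.

\subsection{From semidefinite formulations to matrix SOS certificates}
Let $\X'\subseteq\X$ have full measure, and let $\W$ be a finite-dimensional space of
measurable functions on $\X'$. We call $F$ a \emph{$\W$-SOS matrix} if $F=W\T W$ on
$\X'$ for some matrix $W$ with entries in $\W$. The next proof uses the device of
differentiating a semialgebraic factorization at a general point, which comes from
\cite{Faw21,Sch18}.

\begin{proposition}\label{prop:linear}
If $\PP^{m+1}_d$ has a $\vartheta$-approximation of size at most $r$, then there is a
space $\W$ with $\dim\W\le m(r+1)^2$ such that every $F\in\PP^m_d(\vartheta)$ is a
$\W$-SOS matrix.
\end{proposition}
\begin{proof}
Let $\C$ be the approximation. Apply Lemma \ref{lem:factor} to the functions
$F\mapsto v\T F(x)v$ with $(x,v)\in\X\times\RR^{m+1}$, and put $U=A^{1/2}$. Then
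\[
v\T F(x)v=\|U(x,v)B(F)^{1/2}\|_F^2,\qquad\forall F\in\C .
\]
The map $U$ is semialgebraic, so it is differentiable outside a null set. By Fubini's
theorem, there are $v_0\ne0$ and a set $\X'$ of full measure such that $U(x,\cdot)$
is differentiable at $v_0$ for all $x\in\X'$. Choose matrices
$D\in\RR^{m\times(m+1)}$ and $E\in\RR^{(m+1)\times m}$ with $Dv_0=0$ and $DE=I_m$.
Let $U_i(x)$ be the derivative of $U(x,\cdot)$ at $v_0$ along the $i$-th column of
$E$. Let $\W$ be spanned by the entries of $U_1,\dots,U_m$.

If $F\in\PP^m_d(\vartheta)$, then $D\T FD\in\PP^{m+1}_d(\vartheta)\subseteq\C$. With
$B=B(D\T FD)$, we get
\[
s^2\,\zeta\T F(x)\zeta=\|U(x,v_0+sE\zeta)B^{1/2}\|_F^2,
\qquad\forall s\in\RR,\ \zeta\in\RR^m .
\]
In particular $U(x,v_0)B^{1/2}=0$. Dividing by $s^2$ and letting $s\to0$ gives
$\zeta\T F(x)\zeta=\|\sum_i\zeta_iU_i(x)B^{1/2}\|_F^2$ on $\X'$. So $F=W\T W$, where
the $i$-th column of $W$ lists the entries of $U_iB^{1/2}$.
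\end{proof}

\subsection{From arbitrary functions to polynomials}
Proposition \ref{prop:approx} leaves an error that is small only in $L^2$. Such an
error need not have a small SOS certificate. We absorb it by averaging over $\G$,
which turns its square into a constant.

\begin{theorem}\label{th:orbit}
Let $F\in\bS[x]^m_d$ and $M=\max_{\X}\tr F$. Suppose that $F\circ O$ is a $\W$-SOS
matrix for every $O\in\G$, where $\dim\W\le R$. Then for $\tau,\delta\in(0,1/2]$,
\[
T_\tau F+\delta M I_m\in\QM^m_k\qquad\text{for some }\
k=O\bigl(d+\tau^{-3/2}\log^{5/2}(R/\delta)\bigr).
\]
The implied constant is absolute.
\end{theorem}
\begin{proof}
We may assume that $F\ne0$, that $\W$ has minimal dimension among the spaces with the
stated property, and that this dimension is $R$. Let $w=(w_1,\dots,w_R)$ be a basis
of $\W$. For each $O\in\G$ there is a PSD matrix $Z^O$, with $m\times m$ blocks
$Z^O_{ab}$, such that
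\[
F(Ox)=\Phi_O\bigl(w(x)w(x)\T\bigr)\ \text{ on }\X',\qquad\text{where }\
\Phi_O(X)\coloneqq\sum_{a,b=1}^RX_{ab}Z^O_{ab}.
\]
Since $\Phi_O(pp\T)=(p\otimes I_m)\T Z^O(p\otimes I_m)$, the map $\Phi_O$ sends
$\QM^R_h$ into $\QM^m_h$ for every $h$.

\emph{Normalization.} The matrices $B_O=[\tr Z^O_{ab}]_{a,b}$ are PSD, and
$w(x)\T B_Ow(x)=\tr F(Ox)\le M$. The vectors $w(x)$ span $\RR^R$. If all $B_O$ had a
common kernel vector $c\ne0$, then all $Z^O$ would vanish on $c\otimes\RR^m$. We
could then project $w$ onto $c^\perp$, contradicting minimality. So
Lemma \ref{lem:rescale} applies. After a change of basis of $\W$,
\[
\|w(x)\|\le1,\qquad \|Z^O\|\le\tr Z^O\le\Gamma\coloneqq RM .
\]

\emph{Approximation.} Apply Proposition \ref{prop:approx} to $J=ww\T$, extended by
zero outside $\X'$, with $\beta=\delta/R^3$. We obtain $S\in\QM^R_h$, and we may
assume $h\ge d$. Put $e=\Pi_{\le2h}(T_\tau J-S)$. This is a symmetric polynomial
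matrix with $\|e_{ab}\|_2\le\beta$. The point is that $S$ and $e$ do not depend on
$O$. Applying $\Pi_{\le2h}T_\tau$ to $F\circ O=\Phi_O(J)$ gives an identity of
polynomial functions,
\begin{equation}\label{eq:decomp}
(T_\tau F)(Ox)=\Phi_O(S(x))+\sum_{a,b}e_{ab}(x)\,Y^O_{ab},\qquad
Y^O_{ab}\coloneqq\tfrac12(Z^O_{ab}+Z^O_{ba}).
\end{equation}
Here $Y^O_{ab}$ is symmetric and $\|Y^O_{ab}\|\le\Gamma$.

\emph{Absorbing the error.} For a scalar polynomial $u$ of degree at most $2h$ and a
symmetric matrix $Y$ with $\|Y\|\le\Gamma$, we have
\[
uY+\frac{\Gamma(\beta^2+u^2)}{2\beta}I_m
=\frac{(u+\beta)^2(\Gamma I_m+Y)+(u-\beta)^2(\Gamma I_m-Y)}{4\beta}\in\QM^m_{2h}.
\]
Use this for each term of \eqref{eq:decomp}, and replace $x$ by $O^{-1}x$. For every
$O\in\G$ we get
\[
T_\tau F(x)+\frac{\Gamma}{2\beta}\sum_{a,b}
\bigl(\beta^2+e_{ab}(O^{-1}x)^2\bigr)I_m\in\QM^m_{2h}.
\]
This expression is continuous in $O$, and $\QM^m_{2h}$ is closed and convex. So its
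average over $\G$ lies in $\QM^m_{2h}$. By \eqref{eq:haar}, the average equals
$T_\tau F+\kappa I_m$ for a constant $\kappa\le\Gamma R^2\beta=\delta M$. Take $k=2h$.
\end{proof}

\subsection{The comparison theorem}
\begin{theorem}\label{th:opt}
There is an absolute constant $C$ with the following property. Suppose that
$\PP^{m+1}_d$ has a $\vartheta$-approximation of size at most $r$, and let
$0<\varepsilon\le1$. Then
\[
\PP^m_d\bigl((1+\varepsilon)\vartheta\bigr)\subseteq\QM^m_k
\qquad\text{for all }\
k\ge C\,d^3\varepsilon^{-3/2}\log^{5/2}(2rm/\varepsilon).
\]
\end{theorem}
\begin{proof}
Let $F\in\PP^m_d((1+\varepsilon)\vartheta)$. Then $\bar F\succeq0$ and
$\ker\bar F\subseteq\ker F(x)$ on $\X$. So $F=\bar F^{1/2}(I_m+H)\bar F^{1/2}$ for
some $H\in\bS[x]^m_d$ with $\bar H=0$ and
$\|H(x)\|\le1/((1+\varepsilon)\vartheta)$ on $\X$. It suffices to prove
$I_m+H\in\QM^m_k$.

Put $\tau=\varepsilon/(8d^2)$, and undo the noise in advance by setting
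\[
\widetilde H\coloneqq(1+\varepsilon/4)\sum_{j=1}^de^{\tau j}\,\Pi_jH .
\]
For $x\in\X$ and a unit vector $v$, consider the polynomial
$s\mapsto\sum_js^j\,v\T(\Pi_jH)(x)v$ of degree at most $d$. Its values at
$s=\pm e^{-\xi}$ are $v\T(T_\xi H)(\pm x)v$, so it is bounded by $\max_\X\|H\|$ on
$[-1,1]$. By Chebyshev's extremal inequality, its modulus at $s=e^\tau$ exceeds this
bound by a factor of at most $\exp(d^2(e^\tau-1))\le e^{\varepsilon/4}$. Since
$(1+\varepsilon/4)e^{\varepsilon/4}\le1+\varepsilon$, we obtain
$\|\widetilde H(x)\|\le1/\vartheta$ on $\X$.

Thus $\widetilde F=I_m+\widetilde H$ and all its translates $\widetilde F\circ O$
belong to $\PP^m_d(\vartheta)$, and $\tr\widetilde F\le2m$ on $\X$. By
Proposition \ref{prop:linear}, we may apply Theorem \ref{th:orbit} with
$R=m(r+1)^2$ and $\delta=\varepsilon/(8m)$. For $k$ as in the statement, it gives
\[
(1+\varepsilon/4)(I_m+H)=T_\tau\widetilde F+(\varepsilon/4)I_m\in\QM^m_k.\qedhere
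\]
\end{proof}

\begin{remark}
In the hierarchy of \cite{GW23} for SOS-convex instances of \eqref{eq:RPMIO}, every
$y\in\Y$ with $P(y,\cdot)\in\QM^m_k$ gives a feasible moment vector of value $f(y)$.
For $k$ as in Theorem \ref{th:opt}, the resulting upper bound on $f^\star$ is
therefore at most
\[
\inf\bigl\{f(y)\mid y\in\Y,\ P(y,\cdot)\in\PP^m_d((1+\varepsilon)\vartheta)\bigr\}.
\]
Up to the factor $1+\varepsilon$, this is the guarantee that the competing
$\vartheta$-approximation provides.
\end{remark}

\section{Lower bounds for all semidefinite formulations}\label{sec:lower}
We now apply Lemma \ref{lem:squares} in the space of problem data, with Gaussian
smoothing. No lower bound for the SOS hierarchy is needed as an input.

\subsection{A Gaussian lower bound}
Let $\gamma$ be the standard Gaussian measure on a Euclidean space $V$. Let $\phi$ be
a random unit vector of $V$ with finite support, let $\phi'$ be an independent copy,
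and put
\[
\mu_b\coloneqq\bigl(\E\langle\phi,\phi'\rangle^{2b}\bigr)^{1/2},\qquad b\ge1 .
\]
Overlap moments of this kind govern low-degree tests for a planted signal
\cite{KWB19}. The functional $\Lambda$ below is a truncated planted expectation, as
in pseudo-calibration \cite{BHKKMP19}; see \cite{BR20} for the use of that idea
against linear programs. What Lemma \ref{lem:squares} adds is approximate positivity
of $\Lambda$ for every semidefinite factorization of small size.

\begin{theorem}\label{th:gauss}
Let $\Omega\subseteq V$ be measurable with $\gamma(\Omega)\ge1/2$. Suppose that for
all $g\in\Omega$ and all $\phi$ in the support,
\[
|\langle g,\phi\rangle|\le\kappa\qquad\text{and}\qquad
\kappa-\langle g,\phi\rangle=\tr\bigl(A(\phi)B(g)\bigr),
\]
where $A(\phi),B(g)\in\bS^r_+$ and $B$ is measurable. Then, with
$t=\lceil\log_2(48r^3)\rceil$,
\[
\kappa\ge\frac{\lambda}{5},\qquad\text{where }\
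\lambda\coloneqq\frac1{4\sqrt{t+1}}\,
\min_{1\le b\le t+1}\Bigl(\frac{b!}{\mu_b}\Bigr)^{1/(2b)} .
\]
\end{theorem}
\begin{proof}
Since $\gamma\{|\langle g,\phi\rangle|\le1/2\}<1/2$, we have $\kappa\ge1/2$. So we
may assume $\lambda\ge2$. By Lemma \ref{lem:rescale}, after lowering the matrix size
if necessary, we may also assume $\tr B(g)\le1$ and $\tr A(\phi)\le2\kappa r$. Extend
$B$ by zero outside $\Omega$. Then $0\preceq B\preceq I$, and
\begin{equation}\label{eq:slack}
\tr\bigl(A(\phi)B(g)\bigr)=\mathbf 1_\Omega(g)\bigl(\kappa-\langle g,\phi\rangle\bigr),
\qquad\forall g\in V.
\end{equation}
Let $\mathsf H_su(y)=\int u(y+\sqrt s\,g)\,d\gamma(g)$ be the heat semigroup, and put
$\eta=1/(t+1)$. For a smooth function $u$, write
\[
D_bu(y,\phi)\coloneqq\frac{\lambda^b}{b!}\,
\frac{d^b}{ds^b}\Big|_{s=0}u(y+s\phi).
\]
For a smooth matrix function $X$, define
\[
\Lambda(X)\coloneqq\sum_{b=0}^t\E_\phi\tr\bigl(A(\phi)\,D_bX(0,\phi)\bigr).
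\]
We estimate $\Lambda(\mathsf H_1B)$ from both sides.

\emph{Step 1: Taylor coefficients of smoothed functions.} We claim that for every
bounded measurable scalar function $u$ and every $y\in V$,
\begin{equation}\label{eq:taylor}
\bigl(\E_\phi|D_b\mathsf H_\eta u(y,\phi)|^2\bigr)^{1/2}\le4^{-b}\sup|u|,
\qquad0\le b\le t+1 .
\end{equation}
For $b=0$ this is clear. For $b\ge1$, let
$\psi_\phi(g)=\mathrm{He}_b(\langle g,\phi\rangle)/\sqrt{b!}$, where $\mathrm{He}_b$
is the monic Hermite polynomial. Gaussian integration by parts gives
\[
D_b\mathsf H_\eta u(y,\phi)=\frac{\lambda^b}{\sqrt{\eta^b\,b!}}\,
\bigl\langle u(y+\sqrt\eta\,\cdot\,),\psi_\phi\bigr\rangle_{L^2(\gamma)} .
\]
Since $\langle\psi_\phi,\psi_{\phi'}\rangle_{L^2(\gamma)}=\langle\phi,\phi'\rangle^b$,
the operator $\E_\phi\,\psi_\phi\otimes\psi_\phi$ has Hilbert--Schmidt norm $\mu_b$.
So the left side of \eqref{eq:taylor} is at most
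$\lambda^b(\mu_b/(\eta^bb!))^{1/2}\sup|u|$. The claim follows from the definition of
$\lambda$.

\emph{Step 2: approximate positivity.} Apply Lemma \ref{lem:squares} to $J=B$ and
$T=\mathsf H_\eta$, and smooth once more. This gives
\begin{equation}\label{eq:heat}
\mathsf H_1B=\sum_{j=0}^{t-1}4^j\,\mathsf H_{(t-j)\eta}\bigl(K_j^2\bigr)
+\mathsf H_\eta J_t,\qquad K_j=\mathsf H_\eta J_j .
\end{equation}
Fix $j$ and $y$, and let $X_b=D_bK_j(y,\phi)$. These matrices are symmetric. Applying
\eqref{eq:taylor} to each entry gives
$(\E_\phi\|X_b\|_F^2)^{1/2}\le r\,4^{-j-b}$. By the Leibniz rule,
\[
\sum_{b=0}^tD_b\bigl(K_j^2\bigr)(y,\phi)=\sum_{a+b\le t}X_aX_b
=\Bigl(\sum_{a=0}^tX_a\Bigr)^2-\sum_{\substack{a,b\le t\\a+b>t}}X_aX_b .
\]
The square has nonnegative trace against $A(\phi)$. Also
$|\tr(A(\phi)X_aX_b)|\le2\kappa r\|X_a\|_F\|X_b\|_F$. By the Cauchy--Schwarz
inequality,
\[
\Lambda\bigl(K_j^2(y+\cdot\,)\bigr)\ge-2\kappa r^3\,16^{-j}\sum_{i>t}(i+1)4^{-i}
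\ge-2\kappa r^3\,16^{-j}2^{-t}.
\]
This bound is uniform in $y$, and $\mathsf H_s(K_j^2)$ is an average of the
translates $K_j^2(y+\cdot\,)$. So the bound holds for $\mathsf H_s(K_j^2)$ too. For
the remainder, \eqref{eq:taylor} gives
$|\Lambda(\mathsf H_\eta J_t)|\le\frac43\cdot2\kappa r^2\,4^{-t}$. Summing in
\eqref{eq:heat}, we obtain
\begin{equation}\label{eq:below}
\Lambda(\mathsf H_1B)\ge-\tfrac{16}3\,\kappa r^3\,2^{-t}\ge-\kappa/8 .
\end{equation}

\emph{Step 3: evaluation.} Let $\chi=\mathsf H_1\mathbf 1_\Omega$. Smoothing
\eqref{eq:slack} and integrating by parts, we find
\[
\tr\bigl(A(\phi)\,(\mathsf H_1B)(s\phi)\bigr)
=(\kappa-s)\,\chi(s\phi)-\frac d{ds}\chi(s\phi).
\]
With $c_b=\E_\phi D_b\chi(0,\phi)$, it follows that
\[
\Lambda(\mathsf H_1B)=\kappa\sum_{b=0}^tc_b-\lambda\sum_{b=0}^{t-1}c_b
-\frac1\lambda\sum_{b=1}^{t+1}b\,c_b .
\]
Here $c_0=\gamma(\Omega)\in[1/2,1]$. Applying \eqref{eq:taylor} to
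$u=\mathsf H_{1-\eta}\mathbf 1_\Omega-1/2$ gives $|c_b|\le4^{-b}/2$ for
$1\le b\le t+1$. Therefore, using $\lambda\ge2$,
\[
\Lambda(\mathsf H_1B)\le\frac76\kappa-\frac\lambda3+\frac2{9\lambda}
\le\frac76\kappa-\frac5{18}\lambda .
\]
Together with \eqref{eq:below}, this yields $\lambda\le5\kappa$.
\end{proof}

\subsection{Robust linear and polynomial matrix inequalities}
\begin{theorem}\label{th:lower}
For each $d\ge1$ there is $c_d>0$ such that every $\vartheta$-approximation of
$\PP^m_d$ of size at most $r$ satisfies:
\begin{enumerate}
\item[\upshape(i)] $\vartheta\ge c_d\min\{n,m\}^{d/4}/\log^{(d+2)/4}(2r)$;
\item[\upshape(ii)] if $d\ge3$, then $\vartheta\ge c_d\,n^{(d-2)/4}/\log^{d/4}(2r)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Define integers $p$ and $q$ by
\[
\text{(i)}\ \ p=\min\{\lfloor n/d\rfloor,\lfloor m/2\rfloor\},\ q=d+2;
\qquad\text{(ii)}\ \ p=\lfloor n/d\rfloor,\ q=d.
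\]
If $p=0$, the claim follows from $\vartheta\ge1$ for small $c_d$, so let $p\ge1$.
Regard $g\in V=(\RR^p)^{\otimes q}$ as a $q$-linear form. Let $\|g\|_{\rm inj}$ be
its maximum over $q$-tuples of unit vectors.

\emph{The instances.} Take $d$ disjoint blocks of $p$ coordinates of $x$. Multiply
them by $\sqrt d$ on the sphere and by $p^{-1/2}$ on the hypercube, and call the
results $\xi_1,\dots,\xi_d$. Then $\prod_i\|\xi_i\|\le1$ on $\X$, and every
$d$-tuple from $\{\pm p^{-1/2}\}^p$ arises from some $x\in\X$. In case (i), let
$Y_g(x)$ be the $p\times p$ matrix of the bilinear form
$g(\xi_1,\dots,\xi_d,\cdot\,,\cdot\,)$, and put
\[
H_g(x)\coloneqq\begin{bmatrix}0&Y_g(x)\\Y_g(x)\T&0\end{bmatrix},
\]
padded with zeros to order $m$. In case (ii), put
$H_g(x)\coloneqq g(\xi_1,\dots,\xi_d)I_m$. In both cases
\[
H_g\in\bS[x]^m_d,\qquad\bar H_g=0,\qquad\|H_g(x)\|\le\|g\|_{\rm inj}\ \text{ on }\X.
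\]
Let $\phi=z_1\otimes\dots\otimes z_q$, with the $z_i$ independent and uniform on
$\{\pm p^{-1/2}\}^p$. For each value of $\phi$ there are $x\in\X$ and a unit vector
$v$ such that $v\T H_g(x)v=\langle g,\phi\rangle$ for all $g$. In case (i), take
$v=(z_{d+1},z_{d+2},0)/\sqrt2$.

\emph{A bound for every inner approximation.} Let $\C\subseteq\PP^m_d$ have size at
most $r$. We claim that there is $a_q>0$, depending only on $q$, such that
\begin{equation}\label{eq:random}
\gamma\{g\mid\kappa I_m-H_g\in\C\}\ge\tfrac12\quad\Longrightarrow\quad
\kappa\ge a_q\Bigl(\frac p{\log(2r)}\Bigr)^{q/4}.
\end{equation}
Let $\Omega$ be the set on the left. For $g\in\Omega$ we have
$\langle g,\phi\rangle\le\kappa$ on the support of $\phi$. This support is symmetric,
so $|\langle g,\phi\rangle|\le\kappa$. Lemma \ref{lem:factor} provides a
factorization of $\kappa-\langle g,\phi\rangle$ of size $r+1$, so
Theorem \ref{th:gauss} applies with $t=O(\log(2r))$. By Khintchine's inequality,
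\[
\E\langle z_1,z_1'\rangle^{2b}\le(2b-1)!!\,p^{-b}\le(b/p)^b,
\]
and hence $\mu_b\le(b/p)^{qb/2}$. Using $b!\ge(b/e)^b$ and $q\ge2$, we get
\[
\lambda^2\ge\frac1{16(t+1)}\min_{1\le b\le t+1}\frac be\Bigl(\frac pb\Bigr)^{q/2}
=\frac1{16e}\Bigl(\frac p{t+1}\Bigr)^{q/2}.
\]
This proves \eqref{eq:random}.

\emph{Conclusion.} A product of $1/(2q)$-nets of the unit sphere of $\RR^p$ has at
most $(1+4q)^{pq}$ elements, and it determines $\|g\|_{\rm inj}$ within a factor $2$.
By the Gaussian tail bound, $\|g\|_{\rm inj}\le C_q\sqrt p$ with probability at least
$3/4$, where $C_q$ depends only on $q$. For such $g$ and
$\kappa=\vartheta C_q\sqrt p$, we have $\kappa I_m-H_g\in\PP^m_d(\vartheta)$. If $\C$
is a $\vartheta$-approximation, \eqref{eq:random} therefore gives
\[
\vartheta\ge(a_q/C_q)\,p^{(q-2)/4}\log^{-q/4}(2r).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:LMI}
Consider robust LMIs of order $m$ with $n$ parameters in a Euclidean ball or in a
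box, and let $p=\min\{n,m\}$. Every semidefinite approximation with level of
conservatism $\vartheta$ has size $r$ with
\[
\log(2r)\ge c\,p^{1/3}\vartheta^{-4/3},
\]
where $c>0$ is absolute. In particular, if $m=n$, then the least conservatism
attainable at a sufficiently large polynomial size lies between $n^{1/4-o(1)}$ and
$O(n^{1/2})$.
\end{corollary}
\begin{proof}
Take $d=1$ in Theorem \ref{th:lower}(i). The upper bound is from \cite{BEN00,BN02}.
\end{proof}

\begin{remark}
For fixed $d$, size $m\,e^{O(n)}$ suffices for $\vartheta=2$. Indeed, choose a net of
$\X$ with $e^{O(n)}$ points on which the norm of every $H\in\bS[x]^m_d$ reaches half
of its maximum, and impose $\pm2(F(x)-\bar F)\preceq\bar F$ on the net. By
Theorem \ref{th:lower}(ii), bounded $\vartheta$ requires size
$\exp(\Omega(n^{1-2/d}))$. So the power of $n$ in the exponent approaches the optimal
one as $d$ grows.
\end{remark}

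\subsection{An application: minimizing the smallest eigenvalue}
A principal application in \cite{GW23} is the computation of
$\lambda^\star(F)=\min_{x\in\X}\lambda_{\min}(F(x))$. Any $\C\subseteq\PP^m_d$ with
$\C+\RR_+I_m\subseteq\C$ gives the lower bound
\[
\lambda_\C(F)\coloneqq\sup\{\lambda\mid F-\lambda I_m\in\C\}.
\]
Let $p,q$ and $H_g$ be as in the proof of Theorem \ref{th:lower}, and take $F=-H_g$
with Gaussian $g$. Then $\lambda^\star(F)\ge-C_q\sqrt p$ with probability at least
$3/4$. In contrast, \eqref{eq:random} shows that for every such $\C$ of size at most
$r$,
\[
\lambda_\C(F)\le-\frac{a_q}2\Bigl(\frac p{\log(2r)}\Bigr)^{q/4}
\qquad\text{with probability at least }\tfrac12 .
\]
For the SOS hierarchy itself, bounds of this type for random tensors are known
\cite{BGL17,HKPRSS17}. The bound above holds for every semidefinite formulation.

For even $d$, the power $p^{q/4}$ is best possible. To see this, reshape $g$ into a
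square Gaussian matrix of order $p^{q/2}$, placing half of the blocks $\xi_i$ on each
side, and in case (i) one of the two matrix indices on each side. This matrix has
norm $O(p^{q/4})$ with high probability. The norm bound is a certificate of order
$d/2$ that $\kappa I_m-H_g\succeq0$ on $\X$, for some $\kappa=O_q(p^{q/4})$. On these
instances, no SDP of quasi-polynomial size improves on the first level of the
hierarchy by more than a polylogarithmic factor.

\section{An extension to constraint satisfaction}\label{sec:ext}
For scalar problems, Theorem \ref{th:orbit} can be used directly. We illustrate this
with Max-3SAT. An instance is identified with the function
$f\colon\{-1,1\}^n\to[0,1]$ that gives the fraction of satisfied clauses.

As in \cite{LRS15}, a semidefinite relaxation of size $r$ consists of a convex set
$\C$ of size $r$, a map $\iota\colon\{-1,1\}^n\to\C$, and for each instance $f$ an
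affine function $\ell_f$ with $\ell_f\circ\iota=f$. It has ratio $\alpha$ if
$\alpha\sup_\C\ell_f\le\max f$ for all $f$.

We use the following theorem of Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}.
For every $\varepsilon>0$ there is $a>0$ such that, for all large $n$, there are an
instance $f$ with $\max f\le7/8+\varepsilon$ and a linear functional $L$ that is
nonnegative on $\QM^1_{\lfloor an\rfloor}$ and satisfies $L(1)=L(f)=1$.

\begin{corollary}\label{cor:sat}
For every fixed $\alpha>7/8$, a semidefinite relaxation of Max-3SAT with ratio
$\alpha$ has size $\exp(\Omega(n^{2/5}))$.
\end{corollary}
\begin{proof}
We may assume $\alpha\le1$. Choose $\varepsilon>0$ with
$\kappa\coloneqq(7/8+\varepsilon)/\alpha<1$, and take $f$ and $L$ as above. For every
sign change $O$, the function $f\circ O$ is an instance with the same maximum. So
$\kappa-\ell_{f\circ O}\ge0$ on $\C$. Lemma \ref{lem:factor} gives
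\[
\kappa-f(Ox)=\|A(O)^{1/2}B(\iota(x))^{1/2}\|_F^2 .
\]
Thus Theorem \ref{th:orbit} applies to $F=\kappa-f$, with $R=(r+1)^2$ and $M\le1$.
Fix $\tau,\delta\in(0,1/2]$ with $\kappa+\delta<e^{-3\tau}$. Then
$\kappa+\delta-T_\tau f\in\QM^1_k$ for some $k=O(\log^{5/2}(2r))$, and we may assume
$k\ge3$.

If $u$ is the indicator function of a clause, then $T_\tau u-e^{-3\tau}u$ is
nonnegative and depends on at most three variables. Hence it lies in $\QM^1_3$. It
follows that $\kappa+\delta-e^{-3\tau}f\in\QM^1_k$. The functional $L$ is negative on
this function, so $k>\lfloor an\rfloor$.
\end{proof}

\section{Conclusions}\label{sec:concl}
For uncertainty on a sphere or a hypercube, the matrix moment-SOS hierarchy at
polylogarithmic order is essentially no more conservative than any polynomial-size
semidefinite formulation. No such formulation avoids a polynomial loss. The lower
bounds concern a single convex set that approximates all constraints of a given
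format. They do not restrict algorithms that build a different SDP from each instance
in a nonlinear way.

Two quantitative questions remain open. For robust LMIs we have not determined the
exact power of $\min\{n,m\}$ in the best level of conservatism at polynomial size. It
lies between $1/4$ and $1/2$. By Theorem \ref{th:opt}, a lower bound on this power
for the hierarchy at all polylogarithmic orders would extend to every polynomial-size
SDP. We also do not know whether the order $\log^{5/2}(2rm)$ in that theorem can be
reduced to $\log(2rm)$. The same improvement in Theorem \ref{th:orbit} would give
$\exp(\Omega(n))$ in Corollary \ref{cor:sat}.

\end{document}
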